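\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cN}{\mathcal N}\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cI}{\mathcal I}\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}\newcommand{\eps}{\varepsilon}\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

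\begin{document}

\title[A fluid and a freely deforming shell]{Global weak solutions for a fluid interacting with a freely deforming non-linear Koiter shell with limiting strain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fluid-structure interaction, Koiter shell, tangential displacements, weak solutions, geometric rigidity, self-contact}

\begin{abstract}
We construct global-in-time weak solutions of the three-dimensional incompressible Navier--Stokes equations coupled to an immersed, closed, undamped elastic shell. All three components of the displacement are unknown, and displacements, rotations and the initial energy may be large. The stored energy is Koiter's non-linear energy with a limiting strain. It is frame-indifferent and contains no strain gradients. The solutions continue through self-contact; the contact set has zero area at every time, and the shell does not pass through itself. The main tool is a fractional estimate for the strains. It comes from a test function, built from all length scales at once, along which the non-convex energy behaves pointwise like a convex one.
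\end{abstract}

\maketitle

\section{Introduction}

A thin shell in a viscous fluid typically bends, rotates and slides by large amounts while its material is only slightly strained. Koiter's non-linear model \cite{Koi} was designed for this regime. Muha and Schwarzacher \cite{MS} proved the existence of weak solutions for its coupling with the Navier--Stokes equations, under the assumption that every material point moves along a fixed line, the normal of the reference surface. Their solutions exist until the shell touches itself or its energy loses coercivity. The assumption excludes even rigid motions of the shell, and \cite{MS} lists tangential displacements among the questions for future work. In this paper we allow arbitrary displacements, for a Koiter shell whose material has a limiting strain, and we obtain solutions for all times.

Weak solutions with a prescribed direction of displacement were constructed for linear plates and shells in \cite{CDEG,Gra,MC,LR}, and for non-linear Koiter shells in \cite{MS,MR}. The recent strong theory \cite{BMSS,BG} makes the same kinematic assumption. Much less is known without it. \v{C}ani\'c, Gali\'c and Muha \cite{CGM} treat a linear shell and assume a Lipschitz bound for the approximate displacements. \v{C}ani\'c, Muha and Tawri \cite{CMT} treat a linear damped plate, locally in time. Kampschulte, Schwarzacher and Sperone \cite{KSS}, whose result is closest to ours, treat a freely moving non-linear beam in a planar fluid, up to the first collision. For the full Koiter shell there is the short-time strong theory of Cheng and Shkoller \cite{CS}. Solutions past contact were found in \cite{CGH} for a transversally moving beam and in \cite{KMT} for a bulk solid in a compressible fluid.

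Materials with a limiting strain are classical; see \cite{CN,Gent}, and \cite{BMRS} for the analysis with linearized strain. Here the limit expresses the hypothesis of small strains under which Koiter's model is derived.

\subsection{The coupled PDE}
Let $\omega\subset\R^3$ be a smooth closed connected surface with fundamental forms $a,b$ and area element $dx$. For a deformation $y:\omega\to\R^3$ put, in oriented coordinates,
\[
n(y)=\frac{\partial_1y\times\partial_2y}{|\partial_1y\times\partial_2y|},\qquad a(y)=\nabla y^T\nabla y,\qquad b(y)=-\nabla y^T\nabla n(y).
\]
Koiter's strains are $G=a(y)-a$ and $R=b(y)-b$. For a shell of thickness $h$, his energy density is $W_K(y)=Q(x;G,hR)$. Here $Q(x;\cdot)$ is a quadratic form, smooth in $x$, which need not be isotropic. We assume
\begin{equation}\label{A1}
\Lambda^{-1}(|G|^2+|R|^2)\le Q(x;G,R)\le\Lambda(|G|^2+|R|^2),\qquad h|b|\le1 .
\end{equation}
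The energy with limiting strain $\kappa$ is
\[
\cE(y)=h\int_\omega\Phi(W_K(y))\,dx,\qquad \Phi(\lambda)=\lambda+\Theta(\lambda)^2 ,
\]
with $\Phi=\infty$ on $[\kappa^2,\infty)$. The function $\Theta\in C^1([0,\kappa^2))$ is convex and non-negative, and
\begin{equation}\label{A2}
\Theta(0)=0,\qquad\lim_{\lambda\uparrow\kappa^2}\Theta(\lambda)=\infty,\qquad\Theta'\le C_\Theta(1+\Theta)^{17/16}.
\end{equation}
An example is $\Theta(\lambda)=\big((\lambda-\kappa_1^2)_+/(\kappa^2-\lambda)\big)^{16}$, with $\kappa_1<\kappa$ as close to $\kappa$ as one likes. The constitutive law is then exactly Koiter's wherever $W_K\le\kappa_1^2$.

The same fluid fills the interior and the exterior of the shell. Let $\mathbb T=2\nu\sym\nabla u-\pi\Id$ be its stress, $[\mathbb T]$ the jump of the stress in the direction $n(y)$, and $J$ the area ratio of $y$. The problem is
\begin{equation}\label{FSI}
\begin{aligned}
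\varrho_f(\partial_tu+u\cdot\nabla u)&=\dv\mathbb T,\quad\dv u=0&&\text{in }\R^3\setminus y(t,\omega),\\
\varrho_sh\,\partial_t^2y+D\cE(y)&=J\,([\mathbb T]\circ y)\,n(y)&&\text{on }\omega,\\
u\circ y&=\partial_ty&&\text{on }\omega,\\
(u,y,\partial_ty)|_{t=0}&=(u_0,y_0,v_0).
\end{aligned}
\end{equation}

\subsection{Main results}
Let $\cM$ be the set of Lipschitz maps $y:\omega\to\R^3$ such that $\nabla y$ has rank two a.e., $n(y)$ is Lipschitz and $\cE(y)<\infty$. The contact set of a motion is
\[
\cC(t)=\{x:\ y(t,x)=y(t,x')\text{ for some }x'\ne x\},\qquad\cC=\{(t,x):x\in\cC(t)\}.
\]

\begin{theorem}\label{thm:ex}
For every $\Lambda$ there is $\kappa_0(\Lambda)>0$ with the following property. Assume \eqref{A1}, \eqref{A2} and $\kappa\le\kappa_0$. Let $y_0\in\cM$ be injective, $v_0\in L^2(\omega)$ and $u_0\in L^2_{\dv}(\R^3)$. Then \eqref{FSI} has a weak solution on $(0,\infty)$ in the sense of Definition~\ref{def:weak}. Moreover:
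\begin{enumerate}
\item $y(t)$ is an embedding on an initial time interval, and for all times if the initial energy is small;
\item $\cC$ is closed, and $\cC(t)$ has zero area for every $t$;
\item the winding number of $y(t)$ is, up to a fixed sign, the characteristic function of a set whose volume does not depend on $t$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:reg}
Locally in $([0,\infty)\times\omega)\setminus\cC$, this solution satisfies
\[
\nabla y,\ \nabla n(y)\in L^2_tH^{1/24}_x,\qquad\Phi'(W_K(y))\in L^{100/99}_{t,x}.
\]
\end{theorem}

\begin{remark}[On the limiting strain]
The number $\kappa_0$ depends neither on the shape and thickness of the shell nor on the data. The limit allows changes of curvature of order $\kappa/h$, so a thin shell can deform very far. It bounds the strains but controls none of their derivatives, and $\nabla y$ may be discontinuous.
\end{remark}

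\begin{remark}[On the scope]
Before the first contact, the equation holds for all smooth solenoidal test functions. Afterwards it holds for those that are rigid motions near the points of contact, in the spirit of \cite{CGH}. No defect measure appears. We make no claim for the purely quadratic law without a limit, whose membrane part loses ellipticity under strong compression. Unlike \cite{MS}, we have fluid on both sides of the shell, and our regularity statement concerns the constructed solutions only. The exponents are not optimized.
\end{remark}

\subsection{Novelty and significance}
To our knowledge, Theorem~\ref{thm:ex} is the first large-data existence theorem for weak solutions with a frame-indifferent Koiter shell in a three-dimensional fluid. From \cite{MS} we take the principle that the dissipation of the fluid pays for testing the shell equation with a fractional derivative of the deformation. Two new obstacles appear.

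First, deformations with small strain do not form a convex set, and the force that enforces the limit is not monotone. In a region rotated by more than a right angle, moving towards the mean deformation compresses the material further. So a difference quotient at a single scale has no sign. We integrate over all scales, with a weight that grows towards the small ones. The rigidity theorem of Friesecke, James and M\"uller \cite{FJM} then gives a fractional Korn inequality that holds \emph{at almost every point} (Lemma~\ref{lem:korn}; see \cite{Sco} for other fractional rigidity estimates). It can therefore be multiplied by the unbounded stress. The outcome is an inequality of C\'ordoba--C\'ordoba type \cite{CC} for a non-convex energy.

Second, the shape of the shell has two derivatives and its parametrization only one, so linear smoothing of $y$ is not an admissible variation. We mollify the shape and the inverse parametrization, and use the velocities of the resulting family of smooth shells as ambient vector fields.

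\smallskip
\noindent{\bf Outline of the paper.} Section~\ref{sec:weak} introduces coordinates and weak solutions. Section~\ref{sec:test} constructs the test function and its solenoidal extension. Section~\ref{sec:reg} proves the estimate for the shell, and Section~\ref{sec:comp} contains the compactness arguments. Both theorems are proved in Section~\ref{sec:ex}.

\section{Weak solutions}\label{sec:weak}

We take $h$ as the unit of length. Only the positivity of $\varrho_f,\varrho_s,\nu$ matters, so we set them to $1$. The initial energy is
\[
C_0=\cE(y_0)+\tfrac12\|u_0\|_2^2+\tfrac12\|v_0\|_2^2 .
\]
In all estimates, $y$ is assumed to satisfy $\cE(y)\le C_0+1$. Constants $c_*,C_*$, and those implied by $O_*$, depend \emph{only on $\Lambda$}; the number $\kappa_0$ is chosen small with respect to them. Constants $c,C$, and those implied by $O$, may also depend on $\omega,Q,\kappa,\Theta,C_0$ and the radius $r$ of the chart in use. We write $\cH=H^{1/2}(\omega;\R^3)$. The disc of radius $\ell$ about $z\in\R^2$ is $D_\ell(z)$, and $D_\ell=D_\ell(0)$.

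\subsection{The elastic energy}
Convexity and \eqref{A2} give
\begin{equation}\label{Phi}
1\le\Phi'\le C(1+\Theta)^{33/16},\qquad\Theta^2\le\kappa^2\Phi' .
\end{equation}
The function $(1+\Theta)^{-1/16}$ is Lipschitz and vanishes at $\kappa^2$. Hence
\begin{equation}\label{shift}
0\le\eta\le c(1+\Theta(\lambda))^{-1/16}\ \Longrightarrow\ \lambda+\eta<\kappa^2,\quad1+\Theta(\lambda+\eta)\le2(1+\Theta(\lambda)).
\end{equation}
For a smooth field $\phi$ on $\R^3$, let $\delta$ denote the derivative at $\sigma=0$ along $y+\sigma\phi\circ y$, at a fixed material point. Then
\begin{equation}\label{var}
\begin{aligned}
\delta a(y)&=2\nabla y^T(\sym\nabla\phi)\nabla y,\\
\delta b(y)&=n\cdot\nabla^2\phi(\nabla y,\nabla y)+(n\cdot\nabla\phi\,n)\,b(y),
\end{aligned}
\end{equation}
and we define
\[
\cE'(y)[\phi]=\int_\omega\Phi'(W_K(y))\,\delta W_K\,dx .
\]

We use geometric rigidity in the following form.

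\begin{theorem}[{\cite[Theorem 3.1]{FJM}}]\label{FJM}
Let $\Omega\subset\R^2$ be the image of a disc under an $M$-bi-Lipschitz map. Then every $f\in H^1(\Omega;\R^2)$ satisfies
\[
\min_{A\in SO(2)}\int_\Omega|\nabla f-A|^2\le C(M)\int_\Omega\dist^2(\nabla f,SO(2)).
\]
\end{theorem}

The constant depends only on $M$ because the domain enters the proof only through the inequality $\inf_c\|g-c\|_2\le C\|\dist(\cdot,\partial\Omega)\nabla g\|_2$, which is stable under bi-Lipschitz maps.

Suppose that $\dist(\nabla f,SO(2))\le\eta\ll1$ on a disc. On each subdisc, $\nabla f$ is then within $C\sqrt\eta$ of a rotation in the $L^4$ mean. By Morrey's inequality,
\begin{equation}\label{john}
f\text{ is $2$-bi-Lipschitz on the concentric disc of half the radius.}
\end{equation}
This fact goes back to John \cite{John}.

\smallskip
\noindent{\bf Coordinates.}
Fix $r_0\le\kappa/40$ such that normal coordinates about any point of $\omega$ exist on the ball $B_{40r_0}$ and satisfy $|a-\Id|\le\kappa$ there.

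\begin{definition}
A \emph{chart} consists of a point $x_0\in\omega$ with oriented normal coordinates, an oriented Cartesian system $(z,z_3)\in\R^2\times\R$, and a radius $r\le r_0$. A deformation $y\in\cM$ \emph{fits} the chart if $|y(x_0)|<r$ and $|n(y)(x_0)-\mathbf e_3|<r$. It is \emph{isolated} in the chart if, in addition, $y(\omega\setminus B_{20r})$ does not meet $\overline{D_{8r}}\times[-8r,8r]$.
\end{definition}

Let $y$ fit a chart, and write $y=(\varphi,y_3)$. Since $|G|+|R|\le C_*\kappa$, we have $|\nabla n(y)|\le C_*$, and so $\dist(\nabla\varphi,SO(2))\le C_*\kappa$ on $B_{40r_0}$. By \eqref{john}, $\varphi$ is $2$-bi-Lipschitz on $B_{20r_0}$. Every point is the centre of such a chart, so
\begin{equation}\label{sep}
y(x)=y(x'),\ x\ne x'\quad\Longrightarrow\quad\dist_\omega(x,x')\ge20r_0 .
\end{equation}
By invariance of domain, $\xi=\varphi^{-1}:D_{9r}\to B_{20r}$ is well defined. The \emph{sheet} $y(\xi(D_{9r}))$ is the graph of $w=y_3\circ\xi$. We put
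\[
p=\nabla w,\quad E=\nabla\xi,\quad H=\nabla^2w,\qquad q=(\xi,p),\quad U=(E,H).
\]
Then $|w|\le2r$, $|p|+\dist(E,SO(2))\le C_*\kappa$ and $|H|\le C_*$. Thus $q$ is Lipschitz, while $U$ is only bounded. At $x=\xi(z)$,
\begin{equation}\label{forms}
a(y)=E^{-T}(\Id+p\otimes p)E^{-1},\qquad b(y)=\frac{E^{-T}HE^{-1}}{\sqrt{1+|p|^2}} .
\end{equation}
Applying the square root of $Q$ to $(G,R)$, we can write
\[
W_K=|e|^2,\quad e=\hat e(q,U)\in\R^6,\qquad dx=j\,dz,\quad j=\hat\jmath(q,U)\in[\tfrac12,2].
\]
The functions $\hat e,\hat\jmath$ are smooth. After a cut-off far from the relevant values of $U$, their first two derivatives in $U$ are bounded by $C_*$. We abbreviate
\[
\psi=|e|^2<\kappa^2,\qquad\theta=\Theta(\psi),\qquad S=\Phi'(\psi),\qquad\cW=\hat\jmath\,\Phi(|\hat e|^2).
\]
The energy of the sheet is $\int\cW(q,U)\,dz$. In particular $\|\theta\|_{L^2}\le C$.

Covering $\omega$ by charts of radius $r_0$ gives the trace estimate
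\begin{equation}\label{trace}
\|u\circ y\|_{H^{\alpha-1/2}(\omega)}\le C_\alpha\|u\|_{H^\alpha(\R^3)},\qquad\tfrac12<\alpha\le1 .
\end{equation}
If $y(t)$ fits the chart on a time interval and $v=\partial_ty\in L^2_{t,x}$, then
\begin{equation}\label{kin}
\partial_t\xi=-E\underline v,\qquad\partial_tw=v_3-p\cdot\underline v .
\end{equation}
Here $v=(\underline v,v_3)$ is regarded as a function of $z$. To see this, take $f=x_i$ or $f=y_3$ and a test function $\eta(t,z)$ in
\[
\iint f\,(\partial_t\eta)(t,\varphi)\det\nabla\varphi=-\iint\eta(t,\varphi)\det\nabla_{t,x}(f,\varphi).
\]
This identity holds for smooth maps. It survives mollification, because it is linear in the time derivatives and the space derivatives are bounded.

\subsection{Weak coupled solutions}
\begin{definition}\label{def:weak}
A pair $(u,y)$ is a weak solution of \eqref{FSI} if the following hold.
\begin{enumerate}
\item $u\in L^\infty(0,\infty;L^2_{\dv}(\R^3))$ and $\nabla u\in L^2((0,\infty)\times\R^3)$.
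\item $y$ is continuous, $y(0)=y_0$ and $\partial_ty=u\circ y$. For all $t$, $y(t)\in\cM$ and $\cE(y(t))\le C_0$.
\item $\Phi'(W_K(y))$ is locally integrable in $([0,\infty)\times\omega)\setminus\cC$, and
\begin{multline}\label{weak}
\int_0^\infty\Big[\int_{\R^3}\big((\nabla u-u\otimes u):\nabla\phi-u\cdot\partial_t\phi\big)-\int_\omega\partial_ty\cdot\partial_t(\phi\circ y)+\cE'(y)[\phi]\Big]dt\\
=\int_{\R^3}u_0\cdot\phi(0)+\int_\omega v_0\cdot\phi(0,y_0)
\end{multline}
for all solenoidal $\phi\in C_c^\infty([0,\infty)\times\R^3)$ with $\sym\nabla\phi=0$ near $\{(t,y(t,x)):(t,x)\in\cC\}$.
\item For a.e.\ $t$,
\[
\cE(y(t))+\tfrac12\|u(t)\|_2^2+\tfrac12\|\partial_ty(t)\|_2^2+\int_0^t\|\nabla u\|_2^2\le C_0 .
\]
\end{enumerate}
\end{definition}

The set $\cC$ is closed by \eqref{sep}. By \eqref{var}, the integrand of $\cE'(y)[\phi]$ vanishes near $\cC$, so \eqref{weak} is meaningful.

\subsection{Fractional operators}
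From now on $s=1/24$. Let $\rho$ be a smooth radial mollifier that is positive exactly on $D_1$. We write $f_\ell=\rho_\ell*f$ and $\dot f_\ell=\partial_\ell f_\ell$. In a chart, set $K=2s\int_0^r\rho_\ell\,\ell^{-1-2s}d\ell$ and
\[
Lf(z)=\int(f(z)-f(z'))K(z-z')\,dz',\quad\Gamma f(z)=\int|f(z)-f(z')|^2K(z-z')\,dz' .
\]
The kernel vanishes outside $D_r$. It satisfies $K(z)\le C_*|z|^{-2-2s}$, and a reverse bound holds for $|z|\le r/4$. We have $2f\cdot Lf=L|f|^2+\Gamma f$. For $z\in D_{5r}$ and $\ell\le r$, define
\[
o_\ell(z)=\sup_{\ell'\le\ell}\Big(\fint_{D_{\ell'}(z)}|U-U(z)|^2\Big)^{1/2}\le C_*,\qquad\cI(z)=\int_0^ro_\ell(z)^2\,\ell^{-1-2s}d\ell .
\]
The quantity we want to estimate is
\[
\cN(y)=\|U\|_{H^s(D_{2r})}^2+\int_{D_{2r}}\theta^{25/12}dz .
\]
By \eqref{Phi} it controls $\int_{D_{2r}}S^{100/99}$, because $\frac{33}{16}\cdot\frac{100}{99}=\frac{25}{12}=2+2s$.

\section{Solenoidal extensions and smooth approximations}\label{sec:test}

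Let $y$ fit a chart. Theorem~\ref{FJM}, applied to $\xi$, gives $\dist(E_\ell,SO(2))\le C_*\kappa$. So the pair $(\xi_\ell,w_\ell)$ describes a smooth piece of shell. As $\ell$ varies, its material points move with velocity
\[
\phi_\ell=(X_\ell,\ \dot w_\ell+X_\ell\cdot p_\ell),\qquad X_\ell=-E_\ell^{-1}\dot\xi_\ell .
\]
We regard $\phi_\ell$ as a field independent of $z_3$. It splits into a part tangent to the actual sheet and a vertical part:
\[
\phi_\ell=(X_\ell,p\cdot X_\ell)+g_\ell\mathbf e_3,\qquad g_\ell=\dot w_\ell+X_\ell\cdot(p_\ell-p).
\]

Since $\rho$ is even, $\dot q_\ell(z)=\int\rho(\zeta)(U(z+\ell\zeta)-U(z))\zeta\,d\zeta$. All derivatives of $\rho_\ell$ have mean zero. Hence, for $i=1,2$,
\begin{equation}\label{moll}
\begin{gathered}
|\dot q_\ell|+|X_\ell|+|U_\ell-U|+\ell|\dot U_\ell|+\ell^i|\nabla^iU_\ell|+\ell^i|\nabla^iX_\ell|\le C_*o_\ell,\\
|p_\ell-p|\le C_*\ell\,o_\ell,\qquad|g_\ell|+|\nabla g_\ell|\le C .
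\end{gathered}
\end{equation}

Fix $\chi=\chi_0^{200}$, where $\chi_0\in C_c^\infty(D_{3r};[0,1])$ equals $1$ on $D_{2r}$. Then $|\nabla\chi|+|\nabla^2\chi|\le C\chi^{99/100}$. With $\mu(\ell)=\ell^{-2s}-r^{-2s}$, our test function is
\begin{equation}\label{Z}
\cZ[y]=-\Big[\chi\Big(\int_0^r\phi_\ell\,\mu(\ell)\,d\ell+m\,\mathbf e_3\Big)\Big]\circ\varphi
\end{equation}
on $\xi(D_{9r})$, and zero on the rest of $\omega$. The number $m$ is chosen so that
\[
g=\chi\Big(\int_0^rg_\ell\,\mu\,d\ell+m\Big)
\]
has integral zero; thus $|m|\le C$.

By \eqref{moll}, $\|(\chi\phi_\ell)\circ\varphi\|_\cH\le C\ell^{-1/2}$, and $\ell^{-1/2}\mu$ is integrable. Therefore $\|\cZ[y]\|_\cH\le C$. By dominated convergence, $\cZ[y]\in\cH$ depends continuously on $(\xi,w)\in C^0\times C^1$.

\begin{proposition}[Solenoidal extension]\label{prop:ext}
Let $y(t)$ be isolated in a chart for all $t$ in an interval $I$, and let $v=\partial_ty\in L^2(I;\cH)$. Then there is a solenoidal field $\cT$, supported in $\overline{D_{4r}}\times[-4r,4r]$, such that $\cT\circ y=\cZ[y]$ and, a.e.\ in $I$,
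\[
\|\cT\|_{H^1(\R^3)}\le C,\qquad\|\partial_t\cZ[y]\|_{L^2(\omega)}+\|\partial_t\cT\|_{H^{-1}(\R^3)}\le C\|v\|_\cH .
\]
\end{proposition}

\begin{proof}
{\bf The time derivative on the shell.} The field $\phi_\ell$ is a smooth function of the bounded quantities $\dot\xi_\ell,E_\ell,\dot w_\ell,p_\ell$. Each has the form $\varkappa*\xi$ or $\varkappa*w$, where $\varkappa$ has mean zero, vanishes outside $D_\ell$ and satisfies $|\varkappa|\le C\ell^{-3}$. Let $D_t=\partial_t+\underline v\cdot\nabla$. By \eqref{kin},
\[
D_t(\varkappa*\xi)(z)=\int\varkappa(z-z')E(z')(\underline v(z)-\underline v(z'))\,dz'.
\]
The same formula holds for $w$, with $p$ in place of $E$ and the additional term $\varkappa*v_3$. So $|D_t\phi_\ell(z)|\le C\ell^{-1}\fint_{D_\ell(z)}|v-v(z)|$. On $D_{3r}$ we obtain
\[
\|D_t\phi_\ell\|_2\le C\ell^{-1/2}\|v\|_\cH,\qquad\|\partial_tX_\ell\|_2\le C\ell^{-1}\|v\|_2 .
\]
Since $p$ is Lipschitz, $\|\partial_tw\|_{H^{1/2}(D_{5r})}\le C\|v\|_\cH$. Now write
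\[
\partial_tg_\ell=\partial_t\dot w_\ell+\partial_tX_\ell\cdot(p_\ell-p)+\dv\big(X_\ell\,\partial_t(w_\ell-w)\big)-(\dv X_\ell)\,\partial_t(w_\ell-w).
\]
This gives $\|\chi\partial_tg_\ell\|_{H^{-1}(\R^2)}\le C\ell^{-1/2}\|v\|_\cH$. Integrating against $\mu$ yields
\[
|\partial_tm|+\|\partial_tg\|_{H^{-1}}+\|\partial_t\cZ[y]\|_2\le C\|v\|_\cH .
\]

{\bf The tangential part.} Take $\beta\in C_c^\infty(-1,1)$ with $\beta(\lambda)=\lambda$ near $0$, and set
\[
A_\ell=\ell\,\beta\big((z_3-w)/\ell\big)\chi X_\ell,\qquad T_\ell=(\partial_3A_\ell,-\dv_zA_\ell).
\]
The field $T_\ell$ is solenoidal and equals $\chi(X_\ell,p\cdot X_\ell)$ on the sheet. It is supported in a layer of volume $C\ell$, where $|T_\ell|+\ell|\nabla T_\ell|\le C$. Hence
\[
\|T_\ell\|_{H^1}\le C\ell^{-1/2},\qquad\|\partial_tT_\ell\|_{H^{-1}}\le C\|\partial_tA_\ell\|_2\le C\|v\|_2 .
\]

{\bf The vertical part.} The function $g$ is Lipschitz and has mean zero. Let $Y$ solve $\dv Y=g$ by Bogovski\u{\i}'s formula on $D_{4r}$. This operator is pseudodifferential of order $-1$ and keeps supports in $\overline{D_{4r}}$ \cite{CM}. So $\|Y\|_{H^1}\le C$ and $\|\partial_tY\|_2\le C\|v\|_\cH$. Take $\gamma\in C_c^\infty(-4r,4r)$ equal to $1$ on $[-3r,3r]$. Then
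\[
\cT=-\int_0^rT_\ell\,\mu\,d\ell-\big(-\gamma'(z_3)Y,\ \gamma(z_3)g\big)
\]
has the stated properties. It vanishes on the rest of the shell because $y$ is isolated.
\end{proof}

\section{The regularity result}\label{sec:reg}

\subsection{Estimates for the structure}
In the next two lemmas $y\in\cM$ fits a chart. We write $\Var_Df=\fint_D|f-\fint_Df|^2$.

\begin{lemma}[Pointwise Korn inequality]\label{lem:korn}
For every disc $D\subset D_{9r}$ of radius $\ell$,
\begin{equation}\label{korn1}
\Var_DU\le C_*\Var_De+C\ell^2 .
\end{equation}
At every Lebesgue point $z\in D_{5r}$ of $U$,
\begin{gather}
o_\ell(z)\le C_*\sum_{i\ge0}\big(\Var_{D_{2^{-i}\ell}(z)}U\big)^{1/2},\label{tele}\\
c_*\Gamma U(z)\le\cI(z)\le C_*\Gamma e(z)+C .\label{korn2}
\end{gather}
\end{lemma}

\begin{proof}
Choose $z_0\in D$ with $\fint_D|e-e(z_0)|^2\le2\Var_De$. Put $P=(\Id+p(z_0)\otimes p(z_0))^{1/2}$ and $A=PE(z_0)^{-1}$, and consider $f=P\varphi\circ A^{-1}$ on $A\xi(D)$. Its Jacobian is positive, so \eqref{forms} gives
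\[
\dist(\nabla f,SO(2))\le|\nabla f^T\nabla f-\Id|\le C_*|e-e(z_0)|+C\ell
\]
at corresponding points. Theorem~\ref{FJM} now gives \eqref{korn1} for $E^{-1}$, and hence for $E$. The second formula in \eqref{forms} then gives it for $H$.

The means of $U$ over the discs $D_{2^{-i}\ell}(z)$ converge to $U(z)$, and consecutive means differ by at most $2(\Var_{D_{2^{-i}\ell}(z)}U)^{1/2}$. This proves \eqref{tele}.

The first inequality in \eqref{korn2} follows from the definitions. For the second, take the norm of \eqref{tele} in $L^2((0,r);\ell^{-1-2s}d\ell)$. By scaling, the $i$-th term is at most $2^{-is}$ times the term with $i=0$. Summing and using \eqref{korn1},
\[
\cI(z)\le C_*\int_0^r\fint_{D_\ell(z)}|e-e(z)|^2\,\ell^{-1-2s}d\ell+C\le C_*\Gamma e(z)+C.\qedhere
\]
\end{proof}

The next lemma replaces Jensen's inequality.

\begin{lemma}\label{lem:jensen}
Let $D=D_\varrho(z)\subset D_{9r}$ and $\varrho\le\eta\le c\varrho^{1/16}$. Suppose that $|\tilde q-q(z)|+|\tilde U-\fint_DU|\le\eta$. Then $\tilde\psi=|\hat e(\tilde q,\tilde U)|^2$ satisfies $\tilde\psi<\kappa^2$ and $\Theta(\tilde\psi)\le C(1+\fint_D\theta)$. Moreover,
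\[
\cW(\tilde q,\tilde U)+c_*(\Var_DU+\Var_D\theta)\le\fint_D\cW(q,U)+C\eta\varrho^{-1/16}\Big(1+\fint_D\cW(q,U)\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathsf V=\Var_DU$, $\bar\jmath=\fint_Dj$ and $\langle f\rangle=\bar\jmath^{-1}\fint_Dfj$. By \eqref{korn1}, $\mathsf V\le C_*\kappa^2+C\varrho^2$. Taylor expansion about $(q(z),\fint_DU)$ gives
\[
\hat e(\tilde q,\tilde U)=\langle e\rangle+O_*(\mathsf V)+O(\eta),\qquad\hat\jmath(\tilde q,\tilde U)\le M\bar\jmath,\quad M:=1+C_*\mathsf V+C\eta .
\]
We have $|\langle e\rangle|\le\kappa$ and $|\langle e\rangle|^2=\langle\psi\rangle-\langle|e-\langle e\rangle|^2\rangle$. So \eqref{korn1} yields
\[
\tilde\psi\le\langle\psi\rangle-c_*\mathsf V+C_*\kappa\mathsf V+C\eta .
\]
Since $\kappa$ is small and $\langle\psi\rangle<\kappa^2$, it follows that $M\tilde\psi+c_*\mathsf V\le\langle\psi\rangle+C\eta$, with a new $c_*$. As $\Phi$ is convex with $\Phi(0)=0$ and $\Phi'\ge1$,
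\[
M\Phi(\tilde\psi)+c_*\mathsf V\le\Phi(M\tilde\psi+c_*\mathsf V)\le\Phi(\langle\psi\rangle+C\eta).
\]

Next, $\Theta(\langle\psi\rangle)\le\langle\theta\rangle\le C/\varrho$. Thus \eqref{shift} applies and gives the first two claims. Together with \eqref{Phi} it also gives
\[
\Phi(\langle\psi\rangle+C\eta)\le\Phi(\langle\psi\rangle)+C\eta\varrho^{-1/16}(1+\Phi(\langle\psi\rangle)).
\]
Finally,
\[
\Phi(\langle\psi\rangle)\le\langle\psi\rangle+\langle\theta\rangle^2=\langle\Phi(\psi)\rangle-\langle|\theta-\langle\theta\rangle|^2\rangle .
\]
Combine the last three displays and multiply by $\bar\jmath$.
\end{proof}

\begin{corollary}\label{cor:lsc}
Let $y^k\in\cM$ have bounded energies and converge to $y$ in $L^2(\omega)$. Then $y\in\cM$ and $\cE(y)\le\liminf\cE(y^k)$. Moreover, $y^k\to y$ uniformly and in $\cH$, and $n(y^k)\to n(y)$ uniformly.
\end{corollary}

\begin{proof}
The maps $y^k$ and $n(y^k)$ are uniformly Lipschitz. The weak continuity of $\partial_1y\times\partial_2y$ shows that $\nabla y$ has rank two and identifies the limit of the normals. Every point is therefore the centre of a chart fitted by all $y^k$ with $k$ large. There $(w^k,q^k)\to(w,q)$ uniformly and $U^k\to U$ weakly-$*$.

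Let $0\le\beta\in C_c(D_{8r})$. Lemma~\ref{lem:jensen} with $\eta=\varrho$ gives
\[
\int\beta\,\cW\Big(q^k,\fint_{D_\varrho(z)}U^k\Big)dz\le\int\beta\,\cW(q^k,U^k)\,dz+o(1)
\]
as $\varrho\to0$, uniformly in $k$. Apply Fatou's lemma, first as $k\to\infty$ and then as $\varrho\to0$. A partition of unity on $\omega$ concludes the proof.
\end{proof}

In particular, $y\mapsto n(y)$ is uniformly continuous in the supremum norms on bounded sets of bounded energy. So fitting a chart, and being isolated in it, are open conditions.

\subsection{Closing the estimate}

\begin{proposition}\label{prop:reg}
Let $\cQ\in C^1(\cH)$, and let $y$ minimize $\cE+\cQ$ over $\cM$. Put $f=-D\cQ(y)\in\cH'$. Then $\Phi'(W_K(y))\in L^1(\omega)$ and
\begin{equation}\label{EL}
\cE'(y)[\phi]=\langle f,\phi\circ y\rangle\qquad\text{for all }\phi\in C^\infty(\R^3;\R^3).
\end{equation}
In every chart fitted by $y$,
\begin{equation}\label{main}
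c\,\cN(y)\le C+\langle f,\cZ[y]\rangle ,
\end{equation}
where $c$ and $C$ do not depend on $\cQ$.
\end{proposition}

\begin{proof}
{\bf Step 1: qualitative regularity.} Let $\tilde\chi=\chi_1^4$, where $\chi_1\in C_c^\infty(D_{7r};[0,1])$ equals $1$ on $D_{6r}$. For small $\ell$ define
\[
(\xi^\ell,w^\ell)(z)=\fint_{D_1}(\xi,w)(z+\ell\tilde\chi(z)\zeta)\,d\zeta .
\]
We have $|\nabla\tilde\chi|+|\nabla^2\tilde\chi|\le C\tilde\chi^{1/2}$. So where $\tilde\chi>0$, the corresponding pair $(q^\ell,U^\ell)(z)$ satisfies the hypothesis of Lemma~\ref{lem:jensen}, with $\varrho=\ell\tilde\chi(z)$ and $\eta=C\ell\tilde\chi(z)^{1/2}$. Note that $\eta\varrho^{-1/16}\le C\ell^{15/16}$. Where $\tilde\chi=0$, the pair equals $(q,U)$ a.e.

By \eqref{john}, $\xi^\ell$ is locally bi-Lipschitz, and it preserves orientation. It equals $\xi$ outside $D_{7r}$. By degree theory it is a bijection onto $\xi(D_{9r})$. Define $y^\ell$ by $y^\ell(\xi^\ell(z))=(z,w^\ell(z))$, and $y^\ell=y$ elsewhere. These maps are uniformly Lipschitz and $|y^\ell-y|\le C\ell$. Hence $\|y^\ell-y\|_\cH\le C\ell^{1/2}$.

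The maps $z\mapsto z+\ell\tilde\chi(z)\zeta$ are diffeomorphisms of $D_{9r}$ with Jacobian $1+O(\ell)$. Integrating Lemma~\ref{lem:jensen} therefore shows that $y^\ell\in\cM$ and
\begin{equation}\label{comp}
\cE(y^\ell)+c_*\int_{D_{6r}}\big(\Var_{D_\ell(z)}U+\Var_{D_\ell(z)}\theta\big)dz\le\cE(y)+C\ell^{15/16}.
\end{equation}
By minimality, the integral is at most $C_\cQ\ell^{1/2}$, where $C_\cQ$ may depend on $\cQ$ and $y$. Hence $\theta\in H^\alpha(D_{5r})$ for $\alpha<1/4$, and so $\theta$ is integrable to every power below $8/3$. By \eqref{Phi}, $S\in L^{5/4}(D_{5r})$.

By \eqref{tele}, $\|o_\ell\|^2_{L^2(D_{5r})}\le C_\cQ\ell^{1/2}$. As $o_\ell$ is bounded, $\|o_\ell\|_{L^5(D_{5r})}\le C_\cQ\ell^{1/10}$. Since $2s<1/10$,
\begin{equation}\label{abs}
\int_0^r\int_{D_{5r}}S\,o_\ell\,dz\ \ell^{-1-2s}d\ell<\infty .
\end{equation}
We use \eqref{abs} only to know that the integrals in Steps 3 and 4 converge absolutely.

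{\bf Step 2: the Euler--Lagrange equation.} Let $\phi$ be smooth and supported in $D_{4r}\times\R$, and let it act on the sheet only. Consider $y^\ell+\sigma\phi\circ y^\ell$ for $0\le\sigma\le\ell^{1/4}$.

On $D_{4r}$, Lemma~\ref{lem:jensen} bounds $\Theta(W_K(y^\ell))$ both by $C/\ell$ and by $C(1+\theta^*)$, where $\theta^*$ is the maximal function of $\theta1_{D_{5r}}$. The perturbation changes $W_K$ by $O(\ell^{1/4})$. So \eqref{shift} shows that the perturbed maps lie in $\cM$, and that along them
\[
\Phi'(W_K)\le C(1+\theta^*)^{33/16}\in L^1
\]
at the material point $\xi^\ell(z)$. Also $U^\ell\to U$ a.e. With $\sigma=\ell^{1/4}\to0$, dominated convergence gives
\[
\sigma^{-1}\big(\cE(y^\ell+\sigma\phi\circ y^\ell)-\cE(y^\ell)\big)\to\int jS\,\delta\psi\,dz .
\]
Furthermore, $\sigma^{-1}(y^\ell+\sigma\phi\circ y^\ell-y)\to\phi\circ y$ in $\cH$. Minimality and \eqref{comp}, applied to $\pm\phi$, yield
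\begin{equation}\label{ELloc}
\int jS\,\delta\psi\,dz=\langle f,\phi\circ y\rangle .
\end{equation}

To get \eqref{EL}, cover $\omega$ by finitely many sets $\xi(D_{2r})$ and normalize the functions $\chi\circ\varphi$ to a partition of unity. Each member is locally a smooth function of $y$. So any $\phi\circ y$ is a sum of variations covered by \eqref{ELloc}.

{\bf Step 3: the pointwise inequality.} For a field $(X,\phi_3)$ depending on $z$ only, the variations at a material point are $\delta\xi=0$ and
\[
\delta p=\nabla\phi_3-\nabla X^Tp,\quad\delta E=-E\nabla X,\quad\delta H=\nabla^2\phi_3-\sum_ip_i\nabla^2X_i-2\sym(H\nabla X).
\]
Insert $\phi_\ell$, and differentiate $E_\ell X_\ell=-\dot\xi_\ell$. This gives
\begin{align*}
\delta p&=\dot p_\ell+H_\ell X_\ell+\nabla X_\ell^T(p_\ell-p),\\
\delta E&=\dot E_\ell+(X_\ell\cdot\nabla)E_\ell+(E_\ell-E)\nabla X_\ell,\\
\delta H&=\dot H_\ell+(X_\ell\cdot\nabla)H_\ell+\sum_i(p_\ell-p)_i\nabla^2X_{\ell,i}+2\sym\big((H_\ell-H)\nabla X_\ell\big).
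\end{align*}
By \eqref{moll},
\begin{equation}\label{quad}
|\delta p|\le C,\qquad|\delta U-\dot U_\ell|\le C_*\,o_\ell^2/\ell .
\end{equation}
The test function was chosen to make this error quadratic.

Replacing $\phi_\ell$ by $\chi\phi_\ell$ multiplies the three variations by $\chi$ and adds, respectively,
\[
g_\ell\nabla\chi,\qquad-EX_\ell\otimes\nabla\chi,\qquad g_\ell\nabla^2\chi+2\sym\big((\delta p-HX_\ell)\otimes\nabla\chi\big).
\]
These terms are $O(\chi^{99/100})$, and so are the variations caused by $m\chi\mathbf e_3$.

Now use \eqref{ELloc} with $\chi\phi_\ell$ and $\chi\mathbf e_3$, and integrate in $\ell$ as in \eqref{Z}. Integration by parts gives $-\int_0^r\dot U_\ell\,\mu\,d\ell=LU$ a.e. Since $\delta\psi=2e\cdot\delta e$ and $|e|\le\kappa$, we obtain from \eqref{quad}
\[
\langle f,\cZ[y]\rangle\ge\int\chi jS\,\big(2e\cdot(\partial_U\hat e)LU-C_*\kappa\cI\big)-C\int\chi^{99/100}S .
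\]
By Taylor's formula at $(q(z),U(z))$,
\[
(\partial_U\hat e)(U(z)-U(z'))=e(z)-e(z')+O_*(|U(z)-U(z')|^2)+O(|z-z'|).
\]
Hence $2e\cdot(\partial_U\hat e)LU\ge L\psi+\Gamma e-C_*\kappa\Gamma U-C$. For small $\kappa$, \eqref{korn2} absorbs both error terms into $\Gamma e$ at each point. Therefore
\begin{equation}\label{step3}
\langle f,\cZ[y]\rangle\ge\int\chi jS\,L\psi+c_*\int\chi S\,\Gamma U-C\int\chi^{99/100}S .
\end{equation}

{\bf Step 4: the stress.} Let $\Psi=\Phi(\psi)=\psi+\theta^2$, and write $\Delta F=F(z)-F(z')$. Convexity of $\Theta$ gives $S(z)\Delta\psi\ge\Delta\Psi+|\Delta\theta|^2$. By the symmetry of $K$,
\[
\int\chi jS\,L\psi\ge\int\chi j\,\Gamma\theta+\frac12\iint\Delta(\chi j)\,\Delta\Psi\,K(z-z').
\]
We have
\begin{align*}
|\Delta(\chi j)|&\le C_*\min\{\chi(z),\chi(z')\}|\Delta U|+C|z-z'|,\\
|\Delta\Psi|&\le C_*\kappa|\Delta U|+C|z-z'|+\kappa\big(S(z)^{1/2}+S(z')^{1/2}\big)|\Delta\theta| ,
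\end{align*}
where the second line uses \eqref{Phi}. Since $\Psi$ is bounded in $L^1$, we also have $\iint|z-z'|(1+|\Delta\Psi|)K\le C$. So the double integral is at most $C_*\kappa\int\chi(S\,\Gamma U+\Gamma\theta)+C$ in absolute value. For small $\kappa$, \eqref{step3} becomes
\begin{equation}\label{step4}
c_*\int\chi(\Gamma U+\Gamma\theta)\le\langle f,\cZ[y]\rangle+C+C\int\chi^{99/100}S .
\end{equation}

The function $\chi^{1/2}$ is Lipschitz, and $H^s(\R^2)\subset L^{2/(1-s)}$. Hence
\[
\int\chi\theta^{2+2s}\le\|\chi^{1/2}\theta\|^2_{2/(1-s)}\|\theta\|_2^{2s}\le C\int\chi\,\Gamma\theta+C .
\]
On the other hand, \eqref{Phi} and H\"older's inequality give
\[
\int\chi^{99/100}S\le C+C\Big(\int\chi\theta^{2+2s}\Big)^{99/100}.
\]
These integrals are finite by Step 1. Young's inequality absorbs the last term of \eqref{step4}, and \eqref{main} follows.
\end{proof}

\section{Compactness}\label{sec:comp}

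In this section $I$ is a compact interval. The paths $y^k:I\to\cM$ have bounded energies and converge uniformly on $I\times\omega$ to a continuous map $y$.

\begin{lemma}[Elastic forces]\label{lem:force}
Suppose that $y(t)$ fits a chart for all $t\in I$, and that $\int_I\cN(y^k)\,dt$ is bounded. Then $\int_I\cN(y)\le\liminf\int_I\cN(y^k)$. For every smooth $\phi$, the integrand of $\cE'(y^k)[\phi]$ converges to that of $\cE'(y)[\phi]$ in $L^1(I\times B_{r/2})$.
\end{lemma}

\begin{proof}
For fixed $\ell$, $U^k_\ell\to U_\ell$ uniformly. On compact subsets of $D_{2r}$, the difference $U^k-U^k_\ell$ is $O(\ell^s)$ in $L^2_{t,z}$. As the $U^k$ are bounded, $U^k\to U$ in $L^2(I\times D_{2r})$. Fatou's lemma gives the first claim. In particular, $W_K(y)<\kappa^2$ a.e.

The maps $\varphi^k$ send $B_{r/2}$ into $D_{2r}$, are uniformly bi-Lipschitz, and converge uniformly. So $\nabla y^k$ and $b(y^k)$ converge in measure on $I\times B_{r/2}$. By \eqref{var}, the integrands converge in measure. They are bounded in $L^{100/99}$, and Vitali's theorem applies.
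\end{proof}

\begin{lemma}[Velocities]\label{lem:vel}
Let $u^k$ be bounded in $L^\infty(I;L^2_{\dv})\cap L^2(I;H^1)$ and converge weakly to $u$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\int u^k\cdot\phi$ converges in $L^1(I)$ for all $\phi$ in a dense subset of $L^2_{\dv}$;
\item[(b)] $u^k$ is a weak solution of the Navier--Stokes equations away from the shell $y^k$.
\end{enumerate}
Then $u^k\to u$ in $L^2(I;L^2_{\rm loc})$. Moreover, $u^k\circ y^k\to u\circ y$ strongly in $L^2(I\times\omega)$ and weakly in $L^2(I;\cH)$.
\end{lemma}

\begin{proof}
We first show that (b) implies (a), with $\phi=\curl A$ and $A\in C_c^\infty$. The set $\{(t,y(t,x))\}$ is closed and has measure zero. Let $\eta$ be a smooth space-time cut-off that vanishes near it. For large $k$, the equation bounds $\int u^k\cdot\curl(\eta A)$ in $H^1(I)$, so this part is compact. The remainder is $\int\curl u^k\cdot(1-\eta)A$. Its norm in $L^1(I)$ is at most $C\|(1-\eta)A\|_{L^2(I\times\R^3)}$, which can be made arbitrarily small.

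Under (a), $\int u^k\cdot\phi$ converges in $L^2(I)$ for every $\phi\in L^2$. Expand $u^k$ in the Neumann eigenfunctions of a ball. The $H^1$ bound controls the tails, so $u^k\to u$ in $L^2(I;L^2_{\rm loc})$.

The traces of the spatial mollifications of $u^k$ at a fixed scale $\ell$ therefore converge strongly. By \eqref{trace} with $\alpha=3/4$, mollification changes the traces by $O(\ell^{1/4})$ in $L^2(I\times\omega)$. Finally, \eqref{trace} with $\alpha=1$ gives the bound in $L^2(I;\cH)$.
\end{proof}

\section{The existence result}\label{sec:ex}

\subsection{The approximate system}
We leave the elastic energy unchanged. We penalize the no-slip condition, and we attach the mass of the shell through a relaxation time $\eps\in(0,1)$. This makes the shell equation a gradient flow on short time scales, as in the two-scale method of Bene\v{s}ov\'a, Kampschulte and Schwarzacher \cite{BKS}.

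The unknowns are $u$, $y$ and a velocity $V$. Put
\[
v=\partial_ty,\qquad F=\eps^{-1}(v-u\circ y,\cdot)_\cH,\qquad f=-\partial_tV-F .
\]
The equations are
\begin{gather}
\frac d{dt}\int u\cdot\phi+\int(\nabla u-u\otimes u):\nabla\phi=\langle F,\phi\circ y\rangle\quad(\phi\in H^1,\ \dv\phi=0),\label{ap1}\\
\eps\,\partial_tV=v-V,\label{ap2}\\
\cE'(y)[\phi]=\langle f,\phi\circ y\rangle\quad(\phi\in C^\infty),\label{ap3}
\end{gather}
with $(u,y,V)(0)=(u_0,y_0,v_0)$. The map $y(t)$ need not be injective. Set
\[
\mathsf K=\tfrac12\|u\|_2^2+\tfrac12\|V\|_2^2,\qquad\mathsf D=\|\nabla u\|_2^2+\eps^{-1}\|v-V\|_2^2+\eps^{-1}\|v-u\circ y\|_\cH^2 .
\]

\begin{proposition}\label{prop:approx}
The system \eqref{ap1}--\eqref{ap3} has a solution on $[0,\infty)$ with $y\in H^1_{\rm loc}([0,\infty);\cH)$, $y(t)\in\cM$ and
\begin{equation}\label{apE}
\cE(y(t))+\mathsf K(t)+\int_0^t\mathsf D\le C_0\qquad\text{for all }t .
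\end{equation}
If $y(t)$ fits a chart for all $t$ in a compact interval $I$, then
\begin{equation}\label{apN}
c\int_I\cN(y)\,dt\le C|I|+\int_I\langle f,\cZ[y]\rangle\,dt ,
\end{equation}
with $c,C$ independent of $\eps$.
\end{proposition}

\begin{proof}
{\bf Construction of discrete approximations.} Take increasing $N$-dimensional spaces of solenoidal $C_c^\infty$ fields, with union dense in $H^1_{\dv}$. We seek $u$ in the $N$-th space, starting from the $L^2$ projection of $u_0$. Let $(\cdot,\cdot)_\eps=\eps^{-1}((\cdot,\cdot)_{L^2}+(\cdot,\cdot)_\cH)$. Let $\eta=1/N$, and let $\tau\le1/N$ be chosen below.

Suppose that the approximation has been constructed up to $t_k\le\sqrt N$, with $\cE(y_k)+\mathsf K(t_k)\le C_0+1$. Define
\[
\langle l(t),\zeta\rangle=\eps^{-1}\big((V(t),\zeta)_{L^2}+(u(t)\circ y_k,\zeta)_\cH\big).
\]
Then $\|l(t_k)\|\le C_N$, where $C_N$ denotes constants depending on $N$ and $\eps$ but not on $\tau$ or $k$. For $0<\sigma\le\tau$, Corollary~\ref{cor:lsc} provides a minimizer $y_\sigma\in\cM$ of
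\[
\cE(y)-\langle l(t_k),y-y_k\rangle+\frac1{2\sigma}\|y-y_k\|_\eps^2 .
\]
Write the minimum as $\cE(y_k)-\sigma A(\sigma)$, so that $0\le A(\sigma)\le C_N/\sigma$. Put $v_\sigma=(y_\sigma-y_k)/\sigma$ and $f_\sigma=l(t_k)-(v_\sigma,\cdot)_\eps$. Then $\sigma\|v_\sigma\|_\eps^2\le C_N$, and
\begin{equation}\label{chain}
\cE(y_\sigma)-\cE(y_k)=\sigma\langle f_\sigma,v_\sigma\rangle+\sigma\big(\tfrac12\|v_\sigma\|_\eps^2-A(\sigma)\big).
\end{equation}

No chain rule for $\cE$ is available. Instead we select the step by a discrete form of Struwe's monotonicity trick \cite{Str}, so that
\begin{equation}\label{good}
\tfrac12\|v_\sigma\|_\eps^2-A(\sigma)\le\eta\,(1+\|v_\sigma\|_\eps^2).
\end{equation}
Suppose that \eqref{good} fails at $\sigma$. Use $y_\sigma$ as a competitor for $\sigma'=(1+\eta)\sigma$. Since $(1+\eta)^{-1}\ge1-2\eta$,
\[
(1+\eta)A(\sigma')\ge A(\sigma)+\frac\eta{2(1+\eta)}\|v_\sigma\|_\eps^2\ge(1+\eta)A(\sigma)+\eta^2 .
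\]
As $A(\tau)\le C_N/\tau$, this cannot happen for all $\sigma=\tau(1+\eta)^{-i}$ with $1\le i\le1+2C_N/(\tau\eta^2)$. So \eqref{good} holds for some $\sigma\le\tau$ that is bounded below independently of $k$.

Set $t_{k+1}=t_k+\sigma$ and $y_{k+1}=y_\sigma$. On $(t_k,t_{k+1}]$ put $v=v_\sigma$. There we solve \eqref{ap2} and the Galerkin version of \eqref{ap1}, with $y_k$ in place of $y$ in \eqref{ap1}, $F$ and $\mathsf D$.

{\bf Uniform estimates in $N$.} On this step $f(t)=l(t)-(v,\cdot)_\eps$. Testing with $u$ and $V$ gives
\[
\mathsf K'+\mathsf D=-\langle f(t),v\rangle,\qquad\mathsf K'\le\tfrac14\|v\|_\eps^2 .
\]
So $\mathsf K\le C_N$ on the step. The ordinary differential equations then show that $u$, $V$ and $f$ change by at most $C_N\sigma(1+\|v\|_\eps)\le C_N\sqrt\tau$. Choose $\tau$ so that this is at most $1/N$.

By \eqref{trace}, $\|v\|_\eps^2\le C_\eps(1+\mathsf D)$, with $C_\eps$ independent of $N$. We add \eqref{chain}, use \eqref{good} and sum over the steps:
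\[
\cE(y_{k+1})+\mathsf K(t_{k+1})+\Big(1-\frac{C_\eps}N\Big)\int_0^{t_{k+1}}\mathsf D\le C_0+\frac{C_\eps t_{k+1}}N .
\]
For large $N$ this closes the induction, and the construction reaches the time $\sqrt N$.

{\bf Compactness for $N\to\infty$.} Fix $T$. The affine interpolants of the $y_k$ are bounded in $H^1(0,T;\cH)$ and uniformly Lipschitz in $x$. Along a diagonal subsequence, they and both piecewise constant interpolants converge uniformly to a continuous $y$. The velocities $v$ converge weakly in $L^2(0,T;\cH)$, and $V$ converges weakly in $H^1(0,T;L^2)$.

For each fixed Galerkin field $\phi$, the functions $\int u\cdot\phi$ are bounded in $H^1(0,T)$. So $u(t)$ converges weakly for every $t$, and Lemma~\ref{lem:vel}(a) applies. This gives \eqref{ap1} and \eqref{ap2} in the limit. It also shows that the forces $f_\sigma$, as step functions of time, converge weakly to $f$ in $L^2(0,T;\cH')$. Corollary~\ref{cor:lsc} gives \eqref{apE}.

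Proposition~\ref{prop:reg} applies to each pair $(y_{k+1},f_\sigma)$. Suppose that $y$ fits a chart on $I$. Then so do the approximations for large $N$, and their test functions $\cZ$ converge strongly in $L^2(I;\cH)$. Integrating \eqref{main} and using Lemma~\ref{lem:force} gives \eqref{apN}. Finitely many sets $I\times B_{r/2}$ of this kind cover $[0,T]\times\omega$. So Lemma~\ref{lem:force} also turns \eqref{EL} into \eqref{ap3}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:ex} and~\ref{thm:reg}}
Let $(u^\eps,y^\eps,V^\eps)$ be the solutions just constructed. By \eqref{apE} and \eqref{trace}, $v^\eps$ is bounded in $L^2(0,T;\cH)$ for every $T$. Along a subsequence, $y^\eps\to y$ locally uniformly and $u^\eps\to u$ weakly. By Lemma~\ref{lem:vel}(b) and \eqref{apE},
\begin{equation}\label{conv}
u^\eps\to u\ \text{ in }L^2(0,T;L^2_{\rm loc}),\qquad v^\eps,V^\eps\to\partial_ty=u\circ y\ \text{ in }L^2((0,T)\times\omega).
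\end{equation}
Together with Corollary~\ref{cor:lsc}, this gives parts (1), (2) and (4) of Definition~\ref{def:weak}.

\smallskip
\noindent{\bf Uniform estimates in $\eps$.}
Let $(t_0,x_0)\notin\cC$. Take the origin at $y(t_0,x_0)$ and $\mathbf e_3=n(y(t_0))(x_0)$. Then $|\varphi|\ge10r$ on $B_{20r_0}\setminus B_{20r}$, and the rest of the shell has positive distance from the origin. So $y(t_0)$ is isolated in this chart if $r$ is small. The same holds for $y^\eps(t)$, for all small $\eps$ and all $t$ in a compact neighbourhood $I$ of $t_0$ in $[0,\infty)$.

Let $\cZ=\cZ[y^\eps]$, and let $\cT$ be its extension from Proposition~\ref{prop:ext}. Since $\cT\in L^\infty H^1\cap H^1H^{-1}$, mollification shows that it is admissible in \eqref{ap1}. Therefore
\begin{multline*}
\int_I\langle f^\eps,\cZ\rangle=-\Big[\int_\omega V^\eps\cdot\cZ+\int_{\R^3}u^\eps\cdot\cT\Big]_{\partial I}\\
+\int_I\Big(\int_\omega V^\eps\cdot\partial_t\cZ+\langle\partial_t\cT,u^\eps\rangle+\int_{\R^3}(u^\eps\otimes u^\eps-\nabla u^\eps):\nabla\cT\Big).
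\end{multline*}
By Proposition~\ref{prop:ext} and \eqref{apE}, the right-hand side is at most
\[
C+C\int_I\big(1+\|v^\eps\|_\cH^2+\|u^\eps\|_{H^1}^2\big)\,dt .
\]
So \eqref{apN} bounds $\int_I\cN(y^\eps)$ independently of $\eps$.

\smallskip
\noindent{\bf Passing to the limit.}
Lemma~\ref{lem:force} gives $\int_I\cN(y)<\infty$. Both $\nabla y$ and $\nabla n(y)$ are smooth functions of $(p,U)\circ\varphi$, and $\varphi$ is bi-Lipschitz. This proves Theorem~\ref{thm:reg}.

Let $\phi$ be as in Definition~\ref{def:weak}. Adding \eqref{ap1} and \eqref{ap3} cancels $F$. The result is \eqref{weak} for $(u^\eps,y^\eps)$, with the inertial term $V^\eps\cdot(\partial_t\phi+\nabla\phi\,v^\eps)$, where $\phi$ is evaluated at $y^\eps$. All terms except the elastic one converge by \eqref{conv}. For small $\eps$, the elastic integrand vanishes in a fixed neighbourhood of $\cC$. The rest of its support is covered by finitely many sets $I\times B_{r/2}$ as above, on which Lemma~\ref{lem:force} applies. Hence $(u,y)$ is a weak solution.

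\smallskip
\noindent{\bf Proof of (1).}
The set $\cC$ is closed and $\cC(0)$ is empty. This gives the initial interval. For the second claim, suppose that there are non-injective $y^k\in\cM$ with $\cE(y^k)\to0$. After translations, a subsequence converges to some $\bar y$ with zero energy. By \eqref{sep}, $\bar y$ is not injective. By \eqref{korn1} and Campanato's criterion, $\bar y\in W^{2,\infty}$. Its frame solves the same linear Gauss--Weingarten system as the frame of $\omega$. So $\bar y$ is a rigid motion, which is a contradiction.

\smallskip
\noindent{\bf Proof of (2).}
We show that near each point $(t_0,x_0)$, the set $\cC(t)$ is independent of $t$ up to null sets. Since $\omega$ is compact and $\cC(0)=\emptyset$, this suffices.

By \eqref{sep}, $y(t_0,x_0)$ has finitely many other preimages. Near $(t_0,x_0)$, contact can occur only with the sheets through these preimages. A sheet with a different tangent plane meets ours transversally, and hence in a null set. A sheet with the same tangent plane is a graph $\tilde w$, uniformly $C^{1,1}$, in a small chart of our sheet, for $t$ in an interval $I$ about $t_0$. Let $d=\tilde w-w$. It remains to prove that $\{x\in B_{r/2}:d(t,\varphi(t,x))=0\}$ is independent of $t$ up to null sets.

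By \eqref{kin} and $\dv u=0$, we have $\partial_td+\dv_z\int_w^{\tilde w}\underline u\,dz_3=0$. So for Lipschitz $\beta$ supported in $B_r$,
\[
\frac d{dt}\int d\;\beta\circ\xi\,dz=\int\nabla(\beta\circ\xi)\cdot\int_w^{\tilde w}\big(\underline u(z,z_3)-\underline u(z,w)\big)dz_3\,dz .
\]
The inner integral is bounded by $|d|^{3/2}\gamma$, where $\gamma^2=|\int_w^{\tilde w}|\partial_3u|^2dz_3|$. Note that $\gamma\in L^2_{t,z}$, and that $\gamma=0$ where $d=0$.

For $x\in B_{r/2}$ and $\ell<r/2$, define
\[
M_\ell=\sup_{\varphi(B_\ell(x))}|d|,\qquad N_\ell=\ell^{-4}\sup_\beta\int d\;\beta\circ\xi\,dz .
\]
Here $\beta$ ranges over the $\ell^{-1}$-Lipschitz functions that vanish outside $B_\ell(x)$. We claim that
\begin{equation}\label{MN}
cN_\ell\le\ell^{-2}M_\ell\le C(1+N_\ell).
\end{equation}
The first inequality is clear. For the second, note that $d$ is within $C\ell^2$ of an affine function on $D_{2\ell}(\varphi(x))$. Suppose that $\ell^{-2}M_\ell$ is large. Then $d$ has one sign, and $|d|\ge cM_\ell$, on a disc of radius $c\ell$ inside $D_{\ell/2}(\varphi(x))\subset\varphi(B_\ell(x))$. Taking $\beta\circ\xi$ to be a bump on that disc proves \eqref{MN}.

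The function $t\mapsto N_\ell$ is absolutely continuous, with $|\partial_tN_\ell|\le C\ell^{-5}\int_{\varphi(B_\ell(x))}|d|^{3/2}\gamma$. Where $N_\ell\le1$, \eqref{MN} gives $|d|\le C\ell^2$ in this integral. Therefore
\[
\int_I\int_{B_{r/2}}|\partial_t\min\{N_\ell,1\}|\le C\int_I\int_{D_{3r}}\gamma\,1_{\{|d|\le C\ell^2\}}\to0\qquad(\ell\to0).
\]
Now fix $t$. Where $d\ne0$, we have $N_\ell\to\infty$. At almost every zero of $d$, the function $d$ is twice differentiable with vanishing derivatives, so $M_\ell=o(\ell^2)$ and $N_\ell\to0$. Thus $\min\{N_\ell,1\}\to1_{\{d\circ\varphi\ne0\}}$ in $L^1(B_{r/2})$ for every $t$. By the last display, the limit does not depend on $t$.

\smallskip
\noindent{\bf Proof of (3).}
Let $\mathsf w(t,\cdot)$ be the winding number of $y(t)$. By Gauss's integral it is a sum of double layer potentials of uniformly $C^{1,1}$ graphs with bounded densities, so it is bounded. For smooth $\phi$,
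\[
\int_{\R^3}\mathsf w\dv\phi=\int_\omega\phi(y)\cdot n\,J\,dx,\qquad\frac d{dt}\int_\omega\phi(y)\cdot n\,J\,dx=\int_\omega(\dv\phi)(y)\,\partial_ty\cdot n\,J\,dx .
\]
Both identities are classical for smooth $y$ and follow in general by mollification. The first extends to $\phi\in H^1$ by \eqref{trace}.

Given a test function $\eta$, use both identities with $\dv\phi=\eta$, and then the first with $\phi=\eta u$. This gives $\partial_t\mathsf w+\dv(\mathsf wu)=0$. Bounded solutions of the transport equation with a solenoidal $L^2H^1$ field are renormalized \cite{DL}. So $\int\beta(\mathsf w)$ is constant in time whenever $\beta\in C^1$ and $\beta(0)=0$. The function $\mathsf w$ is integer-valued, and $\pm\mathsf w(0)$ is a characteristic function. The claim follows, and the proof of Theorem~\ref{thm:ex} is complete. \qed

\end{document}
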